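# The driven sine-Gordon equation converges to KPZ: weak universality at every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional stochastic heat equation with a constant drive and a weak periodic force, such as the driven sine-Gordon equation, converges at large scales to the KPZ equation. The microscopic equation has no gradient nonlinearity. The KPZ term is generated by the fluctuations, and we compute its coefficient and show that it does not vanish. This follows from a weak universality theorem for measurable local drifts which are reflection symmetric and periodic in the height. At scale $\varepsilon^{-1}$, the drift may have size $\varepsilon^{\gamma}$ for any $\gamma>0$ instead of the usual $\sqrt\varepsilon$. Only a renormalised coupling constant has to be of order $\sqrt\varepsilon$.

## 1 Introduction

This article determines the large scale behaviour of growth models of the form

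$$\partial_t\tilde h=\partial_x^2\tilde h+f+b\big(\tilde h(t,x+\cdot)\big)+\tilde\xi,\qquad (t,x)\in\mathbf R^+\times(\mathbf T/\varepsilon).\tag{1.1}$$

Here $\mathbf T=\mathbf R/\mathbf Z$, $\tilde\xi$ is space-time white noise, and $f\in\mathbf R$ is a constant drive. The drift $b$ is a small local functional of the interface, which may depend periodically on the height. The main example is $b(g)=\delta\sin g(0)$.

### 1.1 Motivation

The KPZ equation [KPZ86] with coupling constant $a$ reads

$$\partial_th=\partial_x^2h+a(\partial_xh)^2+\xi .$$

We write KPZ$(a)$ for its Cole–Hopf solution [BG97]. This is $h=a^{-1}\log Z$, where $\partial_tZ=\partial_x^2Z+aZ\xi$ in the Itô sense. For $a=0$ it is the solution of the linear equation. The weak universality conjecture asserts that KPZ$(a)$ describes every weakly asymmetric one-dimensional growth model at the scale where its fluctuations stop being Gaussian.

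Hairer and Quastel [HQ18] confirmed this for

$$\partial_t\tilde h=\partial_x^2\tilde h+\sqrt\varepsilon\,F(\partial_x\tilde h)+\tilde\xi\tag{1.2}$$

with smooth Gaussian noise and an even polynomial $F$. Hairer and Xu [HX19] allowed $F\in\mathcal C^{7+}$. Kong and Zhao [KZ22] reached $F\in\mathcal C^{2+}$ by means of a frequency-independent bound on trigonometric functions of Gaussian fields. Poisson noise and other smoothing operators are treated in [KWX24]. For models with an explicit invariant measure, Lipschitz nonlinearities were obtained in [GP16, Yan23], and polynomial ones on the whole line in [Yan25].

In these results the nonlinearity is a function of the slope, it has size $\sqrt\varepsilon$, and $a$ depends linearly on it. For (1.2), $a$ is a Gaussian average of $F''/2$. The physical argument for universality predicts more: the term $(\partial_xh)^2$ should be *generated* under coarse-graining, even if the microscopic equation has no such term. The standard example is the driven sine-Gordon equation

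$$\partial_t\tilde h=\partial_x^2\tilde h+f+\delta\sin\tilde h+\tilde\xi ,\tag{1.3}$$

which models crystal growth and an elastic string pulled through a periodic potential. Krug and Spohn [KS89] predicted KPZ fluctuations for the driven and damped sine-Gordon chain. The generation of the KPZ term appears in the renormalisation group computations of [HKP91, RS94] for two-dimensional surfaces.

To our knowledge the KPZ equation has not been derived from (1.3). For $f\ne0$ no explicit invariant measure is known. The first order coupling vanishes, so $\delta$ has to be much larger than $\sqrt\varepsilon$. Moreover, after rescaling the nonlinearity oscillates in the unknown with the diverging frequency $\varepsilon^{-1/2}$.

### 1.2 Statement of the main theorem

Fix $M\ge0$ throughout, and write $\operatorname{osc}g=\sup g-\inf g$.

**Assumption 1.1.** The map $b:\mathcal C([-1,1])\to\mathbf R$ is Borel measurable and satisfies

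$$b(g+2\pi)=b(g),\qquad b(g(-\,\cdot))=b(g),\qquad \|b\|:=\sup_g\frac{|b(g)|}{(1+\operatorname{osc}g)^M}<\infty .$$

By Girsanov's theorem, (1.1) has a probabilistically weak solution up to a possible explosion time, and it is unique in law. We allow $b$ and $f$ to depend on $\varepsilon$, and set

$$h_\varepsilon(t,x)=\sqrt\varepsilon\,\tilde h(t/\varepsilon^2,x/\varepsilon)-C_\varepsilon t,\qquad \xi(t,x)=\varepsilon^{-3/2}\tilde\xi(t/\varepsilon^2,x/\varepsilon).$$

The initial data $h_\varepsilon(0,\cdot)$ are deterministic, bounded in $\mathcal C^\beta(\mathbf T)$ for every $\beta<\frac12$, and converge uniformly to some $h(0,\cdot)$. We say that the model *converges to* KPZ$(a)$ if there are constants $C_\varepsilon$ such that

$$\sup_{[0,1]\times\mathbf T}|h_\varepsilon-h|\to0\quad\text{in probability},$$

where $h$ is the KPZ$(a)$ solution driven by the same noise $\xi$. This includes the statement that the probability of explosion on this time interval tends to zero.

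For each integer $m\ge1$, Definition 2.7 attaches to $(b,f)$ an *effective coupling* $\Lambda_m(b,f)$. It comes from a perturbative expansion of order $m$ on the whole plane, so it does not depend on the size of the torus. It satisfies $|\Lambda_m(b,f)|\lesssim\|b\|$ for $\|b\|\le1$.

**Theorem 1.2.** *Let $m\ge1$. Let $b_\varepsilon$ satisfy Assumption 1.1, let $f_\varepsilon\in\mathbf R$ be arbitrary, and suppose that*

$$\|b_\varepsilon\|\lesssim\varepsilon^{\frac1{2m}},\qquad \varepsilon^{-1/2}\Lambda_m(b_\varepsilon,f_\varepsilon)\to a\in\mathbf R .$$

*Then the model (1.1) converges to* KPZ$(a)$.

**Remark 1.3.** The second hypothesis only selects the scale of observation. Suppose the first one holds, and write $\Lambda=\Lambda_m(b_\varepsilon,f_\varepsilon)$. If $\varepsilon^{-1/2}\Lambda$ is bounded, the theorem applies along subsequences. If $\varepsilon^{-1/2}\Lambda\to\pm\infty$, it applies with $\Lambda^2$ in place of $\varepsilon$ and gives KPZ$(\pm1)$ on that shorter scale. Thus, on scales polynomial in $\|b\|^{-1}$, these models can leave the Gaussian regime only through the KPZ equation.

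### 1.3 Applications to weak universality problems

Let $G$ be a bounded, measurable, $2\pi$-periodic function, with Fourier series $\sum_k\hat G_ke^{ikh}$. Let $P$ be the heat kernel of $\partial_t-\partial_x^2$ on the line. Put

$$S(t,x)=\tfrac12\int P(|t|,x-y)\,|y|\,dy,$$

$$a_G(f)=\sum_{k\ge1}k^3|\hat G_k|^2\int_0^\infty\!\!\int_{\mathbf R}x^2P(t,x)\sin(kft)\,e^{-k^2S(t,x)/2}\,dx\,dt .\tag{1.4}$$

**Theorem 1.4.** *(i) For every $f\in\mathbf R$, the model*

$$\partial_t\tilde h=\partial_x^2\tilde h+f+\varepsilon^{1/4}G(\tilde h)+\tilde\xi$$

*converges to* KPZ$(a_G(f))$. *If $f\neq0$ and $G$ is not almost everywhere constant, then $a_G(f)$ is nonzero and has the sign of $f$.*

*(ii) The model*

$$\partial_t\tilde h=\partial_x^2\tilde h+\varepsilon^{1/6}G(\tilde h)+\tilde\xi$$

*converges to* KPZ$(a)$ *with*

$$a=c_*\,\hat G_0\sum_{k\ge1}\frac{|\hat G_k|^2}{k^8},\qquad c_*=\int_0^\infty\!\!\int_{\mathbf R}t\,x^2P(t,x)\,e^{-S(t,x)/2}\,dx\,dt\in(0,\infty).$$

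Part (i) is the weak potential limit of (1.3). Part (ii) contains its high temperature limit at fixed drive and fixed potential. Indeed, a parabolic change of variables turns $\partial_th=\partial_x^2h+G(h)+\sqrt\Theta\,\xi$ into the equation in (ii) with $\varepsilon^{1/6}=\Theta^{-2}$.

For nonlinearities which depend only on the gradient we obtain the following.

**Theorem 1.5.** *Let $b$ satisfy Assumption 1.1 and $b(g+c)=b(g)$ for all $c\in\mathbf R$. There are numbers $\mu_1,\mu_2,\dots$ such that, whenever $\mu_1=\dots=\mu_{m-1}=0$, the model (1.1) with drift $\varepsilon^{1/(2m)}b$ converges to* KPZ$(\mu_m)$. *The first one is*

$$\mu_1=\tfrac12\,\partial_\theta^2\big|_{\theta=0}\,\mathbf E\,b(W+\theta\,\mathrm{id}),$$

*where $W$ is a two-sided Brownian motion with $\mathbf EW(x)^2=|x|/2$. If $b(-g)=b(g)$, then $\mu_n=0$ for even $n$.*

This covers the drift $F(\partial_x\rho*\tilde h)$ for a symmetric mollifier $\rho$ and any even Borel function $F$ of polynomial growth. If the Hairer–Quastel constant $\mu_1$ of $F$ vanishes, the strength can be raised from $\varepsilon^{1/2}$ to $\varepsilon^{1/6}$, and the limit is then KPZ$(\mu_3)$.

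**Remark 1.6.** The noise in (1.1) is white, so Theorem 1.5 does not literally contain the results on (1.2) with smooth noise. We also do not treat (1.3) with all parameters fixed, which is a strong universality problem.

### Notations

For $z=(t,x)$ let $|z|=|t|^{1/2}\vee|x|$, and let $\mathcal B(z,r)$ be the corresponding ball. For $j=(j_0,j_1)$ put $\partial^j=\partial_t^{j_0}\partial_x^{j_1}$ and $|j|=2j_0+j_1$. The *order* of $\partial^j$ is $j_0+j_1$. For a function of space we set

$$[h]=\sup_{x,y}\frac{|h(x)-h(y)|}{(1+|x-y|)^{1/2}} .$$

A bound by $s^{\nu+}$ means a bound by $s^{\nu'}$ for every $\nu'>\nu$, where only multiplicative constants may depend on $\nu'$. The coefficient of $\sigma^n$ in a formal power series $X$ is $X^{(n)}$. We write $\|\cdot\|_k$ for the $L^k$ norm of a random variable and $N=\varepsilon^{-1}$. Finally, $\rho$ is a fixed smooth even probability density supported in $[-1,1]$, and $\rho*$ acts in space.

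### Organisation of the article

Section 2 contains the proof of Theorem 1.2. In Section 3 we compute the effective coupling and deduce Theorems 1.4 and 1.5. Two Gaussian lemmas are proved in Appendix A.

## 2 Proof of Theorem 1.2

We first describe the obstacle. The linearisation of (1.3) contains the potential $\delta\cos\tilde h$, which acts at large scales like a white noise of strength $\delta$. Heuristically, it stops being a perturbation at length $\delta^{-2}$, whereas KPZ appears only at length $\delta^{-4}$ or $\delta^{-6}$. We therefore do not expand the solution pathwise. We expand its *law*, for which Girsanov's theorem also removes all derivatives of $b$.

The proof has three steps.

1. We bound every Taylor coefficient of a generating function of the drift, by a flow in the scale (Sections 2.1–2.4). Only the velocity and the coefficient of $(\partial_xh)^2$ have to be tuned.
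2. We show that a truncated Taylor series gives a *positive* approximate supermartingale. This turns the coefficient bounds into an exponential moment bound for the true process (Section 2.5).
3. That bound shows that the Cole–Hopf transform solves the stochastic heat equation up to a negligible error (Section 2.6).

The flow is Polchinski's [Pol84], written with the response field of [MSR73]. Renormalisation group flows for singular SPDEs were developed by Kupiainen [Kup16] and Duch [Duc21], and (2.4) is a relative of Duch's flow of cumulants. Finite range decompositions and the splitting into neutral and charged parts come from constructive field theory; see [BGM04, DH00]. Approximate Cole–Hopf transforms were used in [DT16, FQ15, Yan25].

Fix $m$ and put

$$\gamma=\frac1{2m},\qquad\alpha_0=\frac32,\qquad\alpha_1=\frac32-\frac\gamma2 .$$

Call $b$ *regular* if it is a smooth function of finitely many values of $g$, bounded together with all its derivatives. We assume that $b$ is regular unless stated otherwise. All constants will depend on $b$ only through $\|b\|$.

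### 2.1 The expansion and its flow equation

Let $a,w\in\mathbf R$ with $\|b\|+|a|\le A_0$. Constants may depend on $A_0$ and on the order of the coefficient considered, but never on $w$. Let $\sigma$ be a formal parameter, and put

$$\lambda_\sigma=a\sigma^m,\qquad q(h)=(\partial_x\rho*h)^2,\qquad b_w(h)(t,x)=b\big(h(t,x+\cdot)+wt\big).$$

Given real *counterterms* $\mu_n,v_n,c_n$, define

$$B=\sigma b_w+\Big(\lambda_\sigma-\sum_{n=1}^m\mu_n\sigma^n\Big)q+\sum_{n=1}^{3m-1}v_n\sigma^n,\qquad O=\rho*B-\lambda_\sigma q-\sum_{n=1}^{3m}c_n\sigma^n.\tag{2.1}$$

At the physical value of $\sigma$, the bracket will vanish and $B$ will be the drift of $\tilde h-wt$. The field $O$ is the error made in replacing the drift by the KPZ nonlinearity.

**Lemma 2.1.** *There is a continuous, compactly supported $C_1:\mathbf R^2\to\mathbf R$, even in each variable, with the following property. The Fourier transforms of $C_s(t,x)=sC_1(t/s^2,x/s)$, $s>0$, satisfy, with $\mathfrak p=\omega^2+k^4$,*

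$$\hat C_1\asymp(1+\mathfrak p)^{-1},\qquad\partial_s\hat C_s|_{s=1}\asymp(1+\mathfrak p)^{-21},\qquad\hat C_s\uparrow\mathfrak p^{-1}\ \text{ as }s\uparrow\infty .$$

The proof is in Appendix A. Let $0\le\chi\le1$ be smooth, even in each variable, supported in $\mathcal B(0,1)$, and equal to $1$ near $0$. Put $K_s(t,x)=P(t,x)\chi(t/s^2,x/s)$. A dot denotes $\partial_s$. The kernels $C_s$ and $K_s$ have range $O(s)$, and $\dot K_s$ is smooth and vanishes for $t\le0$. For derivatives of order at most $30$,

$$|\partial^j\dot C_s|\lesssim s^{-|j|},\qquad|\partial^j\dot K_s|\lesssim s^{-2-|j|}.\tag{2.2}$$

We consider functionals of $\Phi=(\varphi,p_0,p_1)$, where $\varphi\in\mathcal C^2$ and the $p_\iota$ are bounded with compact support. We work in two settings.

*The plane.* Fields live on $\mathbf R^2$, and $s\in[1,\infty)$. We put $\varphi_*=0$, $R=1$ and $\bar s=d_s(z)=s$.

*The strip.* Fix $1\le r\le N$, $T\le r^2$, a continuous function $h_0$ on $\mathbf T/\varepsilon$, and $R\ge1\vee[h_0]$. Fields live on $\mathbf R^+\times(\mathbf T/\varepsilon)$, and convolutions start at time $0$. We require $\varphi(0,\cdot)=0$, and that $p_0,p_1$ vanish outside the strip $\{0\le t\le T\}$. We put

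$$\varphi_*=e^{t\partial_x^2}h_0,\qquad\bar s=s\wedge r,\qquad d_s(t,x)=s\wedge(1+t)^{1/2}.$$

For $1\le s\le N$, we periodise both kernels in space and replace $C_s(z-z')$ by $C_s(t-t',x-x')-C_s(t+t',x-x')$. This equals

$$\frac1N\sum_{k\in2\pi\mathbf Z/N}e^{ik(x-x')}\int\sin(\omega t)\sin(\omega t')\,\hat C_s(\omega,k)\,\frac{d\omega}\pi .$$

With $\mathfrak p^{-1}$ in place of $\hat C_s$, this is the covariance of the solution of the linear equation started from zero. We call that covariance $C_{2N}$, let $K_{2N}$ be the periodic heat kernel, and interpolate linearly for $s\in[N,2N]$. By scaling, (2.2) holds for all $s\le2N$, at times $O(N^2)$.

In both settings, $Z_s$ and $Z_{s,s'}$ denote centred Gaussian fields with covariances $C_s$ and $C_{s'}-C_s$. Let $\mathcal H$ be the formal power series solving

$$\mathcal H=\psi+K_s*B(\mathcal H),\qquad\psi=\varphi_*+\varphi+Z_s .$$

Put $X_0=B(\mathcal H)$ and $X_1=e^{\lambda_\sigma(\rho*\mathcal H-\varphi_*-\varphi)}O(\mathcal H)$. Define the formal series

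$$V_s(\Phi)=\log\mathbf E\exp\int(p_0X_0+p_1X_1),\qquad\mathcal F^\iota_s(z;\Phi)=\frac{\delta V_s}{\delta p_\iota(z)},\quad\iota\in\{0,1\}.\tag{2.3}$$

Since $X_\iota=O(\sigma)$, the coefficient $\mathcal F_s^{\iota,(n)}(z)$ is a polynomial of degree less than $n$ in $(p_0,p_1)$. Its kernels are joint cumulants of coefficients of $X_0$ and $X_1$. Because $C_s$ and $K_s$ have finite range, it depends only on the fields and kernels in a ball $\mathcal B(z,O(s))$. As $b$ is regular, all coefficients are smooth in $\Phi$ with polynomially bounded derivatives. This justifies the manipulations below, order by order.

Write $D_\varphi[k]$ and $D_{p_\iota}[k]$ for derivatives in the direction $k$, and let

$$\nabla_k=D_\varphi[k]+\lambda_\sigma D_{p_1}[kp_1].$$

This is the derivative in $\varphi$ with $p_1e^{-\lambda_\sigma\varphi}$ held fixed. For a kernel $\Gamma(y,y')=\sum_ie_i(y)e_i'(y')$ we write $\Gamma(\nabla,\nabla)=\sum_i\nabla_{e_i}\nabla_{e'_i}$, and likewise for other pairs of derivatives. We regard $K_s$ as the kernel $K_s(y-y')$. Then

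$$\partial_se^{V_s}=\Big(\tfrac12\dot C_s(\nabla,\nabla)+\dot K_s(\nabla,D_{p_0})\Big)e^{V_s}.\tag{2.4}$$

The first term is the usual derivative of a Gaussian expectation. For the second, note that at fixed $\psi$ we have $\partial_s\mathcal H=D_\psi\mathcal H[\dot K_s*X_0]$, since both sides solve the same linear equation. The operator $\dot K_s(\nabla,D_{p_0})$ produces exactly this variation, together with the additional factor $\int D_\psi X_0(y)[\dot K_s(\cdot-y)]\,dy$. That factor is zero: $X_0(y)$ depends only on $\psi$ up to the time of $y$, where $\dot K_s(\cdot-y)$ vanishes.

Now differentiate the resulting equation for $V_s$ in $p_\iota(z)$. Let $\tilde\nabla_k=\nabla_k+\iota\lambda_\sigma k(z)$ and

$$\mathcal L_s=\tfrac12\dot C_s(D_\varphi,D_\varphi)+\dot K_s(D_\varphi,D_{p_0}).$$

Let $\tilde{\mathcal L}_s$ be the same operator with $\tilde\nabla$ in place of $D_\varphi$. We obtain $\partial_s\mathcal F^\iota_s=\mathcal L_s\mathcal F^\iota_s+Q^\iota_s$, where

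$$Q_s^\iota=(\tilde{\mathcal L}_s-\mathcal L_s)\mathcal F_s^\iota+\tilde\nabla_{k_s}\mathcal F_s^\iota+D_{p_0}[k_s']\mathcal F_s^\iota,\tag{2.5}$$

$$k_s(y)=\nabla_{\dot C_s(y,\cdot)}V_s+(\dot K_s*\mathcal F^0_s)(y),\qquad k_s'(y)=\nabla_{\dot K_s(\cdot-y)}V_s .$$

In the second setting, causality allows us to restrict $\mathcal F^0_s$ and $k'_s$ to the strip. Note that $Q_s^{\iota,(n)}$ involves only coefficients of order less than $n$. The evolution generated by $\mathcal L_s$ is

$$(\mathcal T_{s,s'}Q)(\varphi,p_0,p_1)=\mathbf E\Big[\big(e^{(K_{s'}-K_s)(D_\varphi,D_{p_0})}Q\big)(\varphi+Z_{s,s'},p_0,p_1)\Big].$$

The exponential is a finite sum because $Q$ is a polynomial in $p_0$. Hence

$$\mathcal F^\iota_{s'}=\mathcal T_{s_0,s'}\mathcal F^\iota_{s_0}+\int_{s_0}^{s'}\mathcal T_{s,s'}Q_s^\iota\,ds.\tag{2.6}$$

### 2.2 Some bounds on local functionals

Fix a point $z$ and a ball $\mathcal B=\mathcal B(z,As)$ with $A\ge1$. In the plane, set

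$$[\Phi]_s=\sum_{1\le j_0+j_1\le2}s^{|j|-1/2}\sup_{\mathcal B}|\partial^j\varphi|+\sum_\iota s^{\alpha_\iota}\sup_{\mathcal B}|p_\iota|,\qquad\|\Phi\|_s=[\Phi]_s+s^{-1/2}|\varphi(z)|.$$

In the strip, we cut $[0,T]\times(\mathbf T/\varepsilon)$ into boxes $I$ of duration $T$ and width between $r$ and $2r$. We then replace $s^{\alpha_\iota}\sup_{\mathcal B}|p_\iota|$ by $\bar s^{\alpha_\iota}\sum_I\sup_{I\cap\mathcal B}|p_\iota|$.

In both settings,

$$\int_{\mathcal B}|p_\iota|\,d_s^{\alpha_\iota-3}\lesssim[\Phi]_s,\qquad\sup_{\mathcal B}|\varphi|\lesssim\bar s^{1/2}\|\Phi\|_s,\tag{2.7}$$

where in the second setting $z$ lies in the strip and $\mathcal B$ is intersected with it. There, the first bound holds because $I\cap\mathcal B$ has diameter $O(\bar s)$ and $t^{(\alpha_\iota-3)/2}$ is locally integrable. The second uses $\varphi(0,\cdot)=0$ when $s\ge r$.

**Definition 2.2.** We write $Q=\mathcal O_s(\mathsf M)$ at $z$ if $Q$ depends only on the restriction of $\Phi$ to $\mathcal B(z,As)$, is a polynomial of bounded degree in $(p_0,p_1)$, and satisfies for every $k\ge0$

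$$|D^kQ(\Phi)[\Psi_1,\dots,\Psi_k]|\le C_k'\,\mathsf M\,(R+[\Phi]_s)^{d_k'}\prod_i\|\Psi_i\|_s .$$

The constants $A,C'_k,d'_k$ must be independent of $s,z,w$ and of the data $N,r,T,h_0,R$.

Moving $z$ by $O(s)$ only changes the constants. The next lemma, proved in Appendix A, is the reason why no regularity of $b$ is needed.

**Lemma 2.3.** *Suppose the counterterms of order at most $n$ are bounded by a constant. Then $\mathcal F_1^{\iota,(n)}(z)=\mathcal O_1(1)$ in both settings. In the plane, the same holds for every fixed $s$, with constants depending on $s$.*

**Lemma 2.4.** *The following hold in both settings.*

*(i) If $Q=\mathcal O_s(1)$, then $\mathcal T_{s,s'}Q=\mathcal O_s(1)$ uniformly in $s'\ge s$.*

*(ii) Suppose that for all $j<n$ and all $\iota,z,s$,*

$$\mathcal F_s^{\iota,(j)}(z)=\mathcal O_s\big(d_s(z)^{\alpha_\iota-3}\,\bar s^{\,j\gamma}s^{0+}\big).\tag{2.8}$$

*Then $Q_s^{\iota,(n)}(z)=\mathcal O_s\big(d_s(z)^{\alpha_\iota-3}\,\bar s^{\,n\gamma}s^{-1+}\big)$.*

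*Proof.* Let $\Gamma$ be one of $s(K_{s'}-K_s)$, $\dot C_s$ and $s^2\dot K_s$. By (2.2), $|\partial^j\Gamma|\lesssim s^{-|j|}$. Cut $\Gamma$ off outside a larger ball and expand it in a Fourier series. This gives

$$\Gamma(y,y')=\sum_i\Gamma_i\,e_i(y)e_i'(y')\quad\text{on }\mathcal B\times\mathcal B,\qquad\sum_i|\Gamma_i|\lesssim1,$$

with $|\partial^je_i|,|\partial^je'_i|\le s^{-|j|}$ up to order two. Such a function has $\|\cdot\|_s$-norm $O(s^{-1/2})$ as a direction for $\varphi$, and $O(s^{3/2})$ as a direction for $p_0$.

In the strip, directions for $\varphi$ must vanish at time $0$. If $\mathcal B$ meets $\{t=0\}$, we subtract from each of them its value at time $0$. This does not change the sum, since $\Gamma$ vanishes when the corresponding time variable is $0$.

It follows that $(K_{s'}-K_s)(D_\varphi,D_{p_0})$ preserves $\mathcal O_s(1)$, and that $\mathcal L_s$ maps $\mathcal O_s(1)$ to $\mathcal O_s(s^{-1})$. By (2.2), $\mathbf E|\partial^jZ_{s,s'}|^2\lesssim s^{1-2|j|}$ for derivatives of order $1$ to $15$. By Sobolev embedding, all moments of $[Z_{s,s'}]_s$ are bounded. This proves (i).

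For (ii), consider first $\tilde{\mathcal L}_s-\mathcal L_s$. Each of its terms arises from $\mathcal L_s$ by replacing at least one $D_\varphi[e]$ with $\lambda_\sigma D_{p_1}[ep_1]$ or $\lambda_\sigma e(z)$. A replacement lowers the order of the coefficient of $\mathcal F$ by $m$. By (2.7), it costs a factor $\bar s^{1/2}=\bar s^{m\gamma}$. So these terms satisfy the bound.

Next, since $V_s$ vanishes at $p_0=p_1=0$,

$$V_s(\Phi)=\sum_\iota\int_0^1\!\!\int p_\iota(y)\,\mathcal F_s^\iota(y;\varphi,\varsigma p_0,\varsigma p_1)\,dy\,d\varsigma,\qquad D_{p_1}[kp_1]V_s=\int kp_1\mathcal F^1_s.\tag{2.9}$$

If $k$ is supported in a ball of radius $O(s)$, only points $y$ within distance $O(s)$ of it contribute to $\nabla_kV_s$. (For $s\ge N$ the whole strip is such a ball.) Hence (2.7) and (2.8) give, for $j<n$,

$$(\nabla_kV_s)^{(j)}=\mathcal O_s\big(\|k\|_s\,\bar s^{j\gamma}s^{0+}\big).$$

Apply this to $k=\dot C_s(y,\cdot)$, of norm $O(s^{-1/2})$, to its $y$-derivatives, and to $k=\dot K_s(\cdot-y)$, of norm $O(s^{-5/2})$. For $\dot K_s*\mathcal F_s^0$, use (2.2) and $\int_{\mathcal B}d_s^{-3/2}\lesssim s^{3/2}$. We find that $k_s^{(j)}$ and $k_s'^{(j)}$, as directions for $\varphi$ and $p_0$, have norm of order $\bar s^{j\gamma}s^{-1+}$. The same holds for their derivatives in $\Phi$, in the sense of Definition 2.2. The Leibniz rule now bounds the last two terms of (2.5). ∎

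The next lemma concerns the plane and $z=0$. Call $Q$ *symmetric* if it is invariant under $\varphi\mapsto\varphi+2\pi$ and under spatial reflection of $\Phi$. The functionals $\mathcal F^\iota_s(0)$ and $Q^\iota_s(0)$ are symmetric. For symmetric $Q$ put

$$\bar Q(\Phi)=\frac1{2\pi}\int_0^{2\pi}Q(\varphi+c,p_0,p_1)\,dc,\qquad\pi_iQ=\frac1{i!}\,\partial_\theta^i\big|_{\theta=0}\bar Q(\theta x,0,0),\quad i\in\{0,2\}.$$

If $Q=\mathcal O_s(1)$, then $|\pi_iQ|\lesssim s^{i/2}$. The field $Z_{s,\infty}$ exists modulo constants, and $\mathbf E(\partial_xZ_{s,\infty})^2=\mathsf e/s$ for a constant $\mathsf e$.

**Lemma 2.5.** *Let $Q=\mathcal O_s(1)$ be symmetric. There are numbers $\tau_0(Q)$ and $\tau_2(Q)$, linear in $Q$ and with $|\tau_i(Q)|\lesssim s^{i/2}$, such that for all $s'\ge s$,*

$$\mathcal T_{s,s'}Q=\tau_0(Q)+\tau_2(Q)\big((\partial_x\varphi(0))^2-\mathsf e/s'\big)+\mathcal O_{s'}\big((s/s')^{\alpha_1}\big).$$

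*Proof. Step 1: the dependence on the height is negligible.* Let $\partial_c=D_\varphi[1]$. We claim that for every $j$,

$$\partial_c^j\mathcal T_{s,s'}Q=\mathcal O_s(s'^{-j/2}).\tag{2.10}$$

If $s'\le2s$, this follows from Lemma 2.4(i), since $\|1\|_s=s^{-1/2}$.

Otherwise let $X=Z_{s,s'}(0)$, whose variance is of order $s'$. Write $Z_{s,s'}=X\zeta+Z'$, where $\zeta=\mathbf E[XZ_{s,s'}]/\mathbf EX^2$ and $Z'$ is independent of $X$. We have $\zeta(0)=1$, and Cauchy–Schwarz gives $\|1-\zeta\|_s=[\zeta]_s\lesssim s'^{-1/2}$. Now expand $\partial_c^j=(D_\varphi[\zeta]+D_\varphi[1-\zeta])^j$. Each $D_\varphi[1-\zeta]$ gives a factor $s'^{-1/2}$. So does each $D_\varphi[\zeta]$, after integration by parts against the density of $X$. This proves (2.10).

A $2\pi$-periodic function differs from its mean by at most a constant times the supremum of its $j$-th derivative, for any $j\ge1$. So $\mathcal T_{s,s'}(Q-\bar Q)=\mathcal O_s(s'^{-j/2})$ for every $j$. Since $\|\Psi\|_s\le s'^{1/2}\|\Psi\|_{s'}$ and $[\Phi]_s\le[\Phi]_{s'}$, we get $\mathcal T_{s,s'}(Q-\bar Q)=\mathcal O_{s'}(s'^{-2})$.

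*Step 2: Taylor expansion.* Let $Q'=\mathcal T_{s,s'}\bar Q$. It is $\mathcal O_s(1)$ and invariant under adding constants to $\varphi$. Put $\theta=\partial_x\varphi(0)$ and $\Phi'=(\varphi-\varphi(0)-\theta x,p_0,p_1)$. Both are linear in $\Phi$, and

$$\|\theta x\|_s\le(s/s')^{1/2}[\Phi]_{s'},\qquad\|\Phi'\|_s\lesssim(s/s')^{\alpha_1}[\Phi]_{s'} .$$

The function $\theta\mapsto Q'(\theta x,0,0)$ is even. Therefore

$$Q'(\Phi)-\pi_0Q'-\theta^2\pi_2Q'=\int_0^1\Big(DQ'(\theta x+\varsigma\Phi')[\Phi']+\frac{(1-\varsigma)^2}2D^3Q'(\varsigma\theta x)[\theta x,\theta x,\theta x]\Big)d\varsigma .$$

The right hand side is $\mathcal O_{s'}(\varpi)$, where $\varpi=(s/s')^{\alpha_1}$.

*Step 3: the coefficients.* On functionals invariant under constants, $\mathcal T_{s,\infty}$ is well defined and satisfies Lemma 2.4(i). Set $\tau_i(Q)=\pi_i\mathcal T_{s,\infty}\bar Q$. Applying $\mathcal T_{s',\infty}$ to the result of Step 2 gives

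$$\mathcal T_{s,\infty}\bar Q=\pi_0Q'+(\theta^2+\mathsf e/s')\,\pi_2Q'+\mathcal O_{s'}(\varpi).$$

Hence $\tau_2(Q)=\pi_2Q'+O(s'\varpi)$ and $\tau_0(Q)=\pi_0Q'+(\mathsf e/s')\pi_2Q'+O(\varpi)$. Insert these in Step 2, and use $\theta^2-\mathsf e/s'=\mathcal O_{s'}(1/s')$. ∎

### 2.3 Choice of the counterterms

**Proposition 2.6.** *There is a unique choice of counterterms such that, in the plane, for all $n\ge1$,*

$$\mathcal F_s^{\iota,(n)}(z)=\mathcal O_s\big(s^{\alpha_\iota-3+n\gamma+}\big).\tag{2.11}$$

*The counterterms are bounded, and continuous in $(a,w)$ uniformly in $b$. For $n\le m$,*

$$\mu_n=\lim_{s\to\infty}\pi_2\,\mathbf E\Big[\Big(\sigma b_w-\sum_{j<n}\mu_j\sigma^jq\Big)(\mathcal H)(0)\Big]^{(n)}.\tag{2.12}$$

*The numbers $\mu_n$ with $n\le m$, and $v_n$ with $n<m$, depend neither on $a$ nor on $m$.*

*Proof.* Translating $z=(t,x)$ to the origin only adds the constant $wt$ to $\varphi$, so we may take $z=0$. We argue by induction on $n$. Let $\nu=\alpha_\iota-3+n\gamma$, and note that $\nu+\alpha_1\ge0$.

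By Lemma 2.4(ii), $Q_s^{\iota,(n)}=\mathcal O_s(s^{\nu-1+})$. Apply Lemma 2.5 to each term of (2.6) with $s_0=1$, using Lemma 2.3 for the first. For bounded counterterms of order $n$, we obtain

$$\mathcal F_s^{\iota,(n)}=g_0(s)+g_2(s)\big((\partial_x\varphi(0))^2-\mathsf e/s\big)+\mathcal O_s(s^{\nu+}),$$

$$g_i(s)=\tau_i(\mathcal F_1^{\iota,(n)})+\int_1^s\tau_i(Q_{s'}^{\iota,(n)})\,ds'.$$

The integrand is $O(s'^{\,\nu+i/2-1+})$. The bound (2.11) is equivalent to $g_i(s)=O(s^{\nu+i/2+})$ for $i=0,2$. This is automatic if $\nu+i/2\ge0$. Otherwise it holds if and only if $g_i(\infty)=0$. So we have to impose $g_i(\infty)=0$ in exactly the following cases.

| | $i=2$ | $i=0$ |
|---|---|---|
| $\iota=0$ | $n<m$ | $n<3m$ |
| $\iota=1$ | $n\le m$ | $n\le 3m$ |

The counterterms of order $n$ do not enter $Q_s^{\iota,(n)}$. They add $-\mu_n\mathbf Eq(\varphi+Z_1)+v_n$ to $\mathcal F_1^{0,(n)}$, and $-\mu_n\mathbf E\,\rho*q(\varphi+Z_1)+v_n-c_n$ to $\mathcal F_1^{1,(n)}$. In both cases they add $-\mu_n$ to $g_2$.

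In the first column, $g_2(\infty)=\lim_s\pi_2\mathcal F_s^{\iota,(n)}$. At $p_0=p_1=0$ we have $\mathcal F^0_s=\mathbf EB(\mathcal H)$, and $\mathcal F_s^1=\mathbf EO(\mathcal H)$ modulo $\sigma^{m+1}$. If $\varphi=c+\theta x$ and we average over $c$, these expectations do not depend on the spatial point. The convolution with $\rho$ in (2.1) then has no effect. So both conditions in the first column reduce to (2.12), which determines $\mu_n$.

With this choice, $g_0(\infty)=\lim_s\pi_0\mathcal F_s^{\iota,(n)}$ in the second column. The two conditions there determine first $v_n$ and then $c_n$. This closes the induction. The independence of $a$ and $m$ follows inductively from these formulae.

It remains to prove continuity. Each counterterm is, up to sign, a uniform limit of $\pi_i\mathcal F_s^{\iota,(n)}$ computed with that counterterm set to zero. For fixed $s$, this quantity is a polynomial of bounded degree in $a$ and in the earlier counterterms. Changing $w$ to $w+w'$ amounts to adding $w't$ to $\varphi$. By Lemma 2.3, the quantity is therefore Lipschitz in all these variables, uniformly in $b$. The claim follows by induction. ∎

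Replacing $(b,a)$ by $(\delta b,\delta^ma)$ amounts to replacing $\sigma$ by $\delta\sigma$. By uniqueness, it multiplies the counterterms of order $n$ by $\delta^n$. Hence

$$|\mu_n(b,w)|\lesssim\|b\|^n,\qquad|v_n(b,a,w)|+|c_n(b,a,w)|\lesssim\big(\|b\|+|a|^{1/m}\big)^n,\tag{2.13}$$

and $|v_n|\lesssim\|b\|^n$ for $n<m$.

Let $\mathsf P$ be the law of $U+W$ on $\mathcal C([-1,1])/2\pi\mathbf Z$. Here $W$ is as in Theorem 1.5, and $U$ is independent and uniform on $[0,2\pi]$. Every $b$ satisfying Assumption 1.1 is the limit in $\mathsf P$-probability of regular $b_j$ that satisfy the assumption, with $\|b_j\|\le2\|b\|$. To see this, approximate the weight $(1+\operatorname{osc})^M$ and the bounded function $b/(1+\operatorname{osc})^M$ separately by smooth cylinder functions, and symmetrise the product.

**Definition 2.7.** For regular $b$ and $f\in\mathbf R$, choose $(\lambda,w,c)$ such that

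$$\lambda=\sum_{n=1}^m\mu_n(b,w),\qquad f-w=\sum_{n=1}^{3m-1}v_n(b,\lambda,w),\qquad c=\sum_{n=1}^{3m}c_n(b,\lambda,w).\tag{2.14}$$

A solution exists by the intermediate value theorem: once $\lambda$ is substituted, the second sum is a bounded continuous function of $w$. For general $b$, let $(\lambda,w,c)$ be a limit point of such triples along an approximating sequence $b_j$. We set $\Lambda_m(b,f)=\lambda$. Theorem 1.2 holds for any of these choices.

### 2.4 The initial value problem

From now on the counterterms are those of Proposition 2.6. An *$r$-box* is a set $[t_0,t_1]\times J$ with $t_1-t_0\le r^2$, where $J$ is an interval of length at most $2r$.

Let $1\le r\le\ell\le N$. Fix an $r$-box, a point $x_0\in J$, a constant $h_\circ$, and functions $\mathsf g_0,\mathsf g_1$ supported in the box with $|\mathsf g_\iota|\le r^{-\alpha_\iota}$. Let $u$ solve the *linear* equation $\partial_tu=\partial_x^2u+\tilde\xi$ on $\mathbf T/\varepsilon$, with filtration $\mathscr G_t$. For $t_0\le t\le t'\le t_1$, set

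$$\mathcal W_{t,t'}(\sigma)=\exp\int_t^{t'}\!\!\int\Big(\mathsf g_0B(u)+\mathsf g_1e^{\lambda_\sigma(\rho*u-h_\circ)}O(u)+B(u)\tilde\xi-\tfrac12B(u)^2\Big),$$

$$R_t=1+[u_t]+\ell^{-1/2}|u_t(x_0)-h_\circ| .$$

The third term in the exponent is an Itô integral.

**Proposition 2.8.** *For every $n\ge1$ there is $d=d(n,m,M)$ such that*

$$\big|\mathbf E\big[\mathcal W_{t,t_1}^{(n)}\mid\mathscr G_t\big]\big|\lesssim R_t^{\,d}\,\ell^{\,n\gamma}N^{0+}.$$

*Proof.* Shift time so that $t=0$. This adds the same constant to $u$ and $h_\circ$. We work in the strip with $h_0=u_0$ and $R=R_0$, and first prove (2.8) for all orders by induction.

Let $z=(t,x)$ lie in the strip, and let $\varkappa>0$ be small depending on $n$. Suppose first that $1\le s\le\varkappa\sqrt t$. By the finite range property, $\mathcal F_s^{\iota,(n)}(z)$ is affected neither by the initial time nor by the periodisation. It equals the functional of the plane evaluated at $(\varphi_*+\varphi,p_0,p_1)$. On the relevant ball, $|\partial^j\varphi_*|\lesssim Rt^{1/4-|j|/2}$ for $j\neq0$, so $[\varphi_*]_s\lesssim R$. Thus (2.8) follows from (2.11).

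Now let $s_0=1\vee\varkappa\sqrt t$. The bound (2.8) holds at $s_0$, by the previous paragraph or by Lemma 2.3. For $s\ge s_0$, we have $d_s(z)\asymp(1+t)^{1/2}$. Enlarge $A$ so that the ball contains $(0,x)$. Since $\varphi(0,\cdot)=0$, for $s'\ge s\ge s_0$ we have

$$\|\Phi\|_s\lesssim[\Phi]_s\le[\Phi]_{s'} .$$

So a functional that is $\mathcal O_s(1)$ at $z$ is also $\mathcal O_{s'}(1)$. Now (2.6) and Lemma 2.4 give (2.8) for all $s'\in[s_0,2N]$, which closes the induction.

By (2.7) and (2.9), $V_{2N}^{(n)}(0,\cdot,\cdot)$ is a polynomial whose multilinear coefficients have norm $O(R^d\ell^{n\gamma}N^{0+})$. Girsanov's formula (A.1) gives, as formal series,

$$\mathbf E\,\mathcal W_{0,t_1}=\exp V_{2N}\big(0,\ \mathsf g_0,\ \mathsf g_1e^{\lambda_\sigma(\varphi_*-h_\circ)}\big).$$

The $\mathsf g_\iota$ have norm $O(1)$, and $|\varphi_*-h_\circ|\lesssim R\ell^{1/2}=R\ell^{m\gamma}$ on the box. Expanding the two exponentials gives the claim, with a larger $d$. ∎

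### 2.5 From the expansion to the process

Let $(b,f)=(b_\varepsilon,f_\varepsilon)$ be as in Theorem 1.2, with $b$ not necessarily regular. Let $(\lambda,w,c)$ be as in Definition 2.7. Set

$$\delta=N^{-\gamma},\qquad\kappa=\gamma/10,\qquad\ell=N^{1-\kappa},\qquad L=N^\eta ,$$

where $\eta>0$ will be chosen small depending only on $m$ and $M$. We have $\|b\|\lesssim\delta$ and $|\lambda|\lesssim\delta^m=N^{-1/2}$. By (2.13), $|f-w|+|c|\lesssim\delta$. Define

$$u=\tilde h-wt,\qquad\mathsf B=b_w(u)+f-w,\qquad\mathsf O=\rho*\mathsf B-\lambda q(u)-c,$$

$$H=\rho*u-\tilde ct,\qquad\tilde c=c+\tfrac\lambda2\|\rho\|_{L^2}^2 .$$

Then $\partial_tu=\partial_x^2u+\mathsf B+\tilde\xi$. If $b$ is regular, we apply the preceding sections to $(b/\delta,\lambda/\delta^m,w)$. By (2.14) and homogeneity, $\mathsf B$ and $\mathsf O$ are the values of $B(u)$ and $O(u)$ at $\sigma=\delta$.

Fix $A_1>1+\sup_\varepsilon\|h_\varepsilon(0)\|_\infty$. Let $\tau$ be the first time $t$ at which one of the following conditions fails:

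- (a) $[u_t]<L$;
- (b) $\|u_t-u_{t'}\|_\infty<L^2\ell^{1/2}$ for all $t'\in[(t-\ell^2)_+,t]$;
- (c) $\|H_t\|_\infty<A_1N^{1/2}$.

For large $N$ we have $\tau>0$, since $[u_0]\lesssim N^{\eta/2}$. If $\eta$ is small, then $|\mathsf B|+|\mathsf O|\lesssim1$ before $\tau$. Constants may now depend on $A_1$ and $\eta$.

**Proposition 2.9.** *Let $1\le r\le\ell$, and let $\mathsf g$ be deterministic and supported in an $r$-box $[t_0,t_1]\times J$. For all large $N$ and every $k$,*

$$\Big\|\mathbf 1_{\tau>t_1}\int\mathsf g\,\mathsf B\Big\|_k\lesssim_kr^{\alpha_0}\|\mathsf g\|_\infty,\qquad\Big\|\mathbf 1_{\tau>t_1}\int\mathsf g\,e^{\lambda H}\mathsf O\Big\|_k\lesssim_kr^{\alpha_1}\|\mathsf g\|_\infty .$$

The second bound is a Boltzmann–Gibbs principle. It says that $e^{\lambda H}\mathsf O$ is smaller than white noise at scale $r$ by the factor $r^{-\gamma/2}$.

*Proof. Step 1: an exponential bound.* Let $b$ be regular and $h_\circ=u(t_0,x_0)$. Let $\mathsf g_0,\mathsf g_1$ be as in Section 2.4, where we allow them to depend on $h_\circ$. We show that

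$$\mathbf E\Big[\mathbf 1_{\tau>t_1}\exp\int\big(\mathsf g_0\mathsf B+\mathsf g_1e^{\lambda(\rho*u-h_\circ)}\mathsf O\big)\Big]\le2.\tag{2.15}$$

The drift is bounded before $\tau$. By Girsanov's theorem, it suffices to prove that, *under the law of the linear equation*,

$$\mathbf E\big[\mathbf 1_{\tau>t_1}\mathcal W_{t_0,t_1}(\delta)\mid\mathscr G_{t_0}\big]\le2\quad\text{on }\{\tau>t_0\}.$$

Let $\sigma_0=\delta N^{\kappa\gamma/2}$, so that $\delta/\sigma_0=\sigma_0\ell^\gamma=N^{-\kappa\gamma/2}$. Fix $n_0\ge10/(\kappa\gamma)$, and put

$$U_t(\sigma)=\sum_{n=0}^{n_0}\sigma^n\,\mathbf E\big[\mathcal W^{(n)}_{t,t_1}\mid\mathscr G_t\big].$$

The exponents $d$ in Proposition 2.8 do not depend on $\eta$. We can therefore choose $\eta$ so small that, for large $N$ and complex $\sigma$,

$$|U_t(\sigma)-1|\le\tfrac12\qquad\text{whenever }|\sigma|\le\sigma_0\text{ and }R_t\le5L^2.\tag{2.16}$$

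In particular this applies on $\{\tau>t\}$.

Divide $[t_0,t_1]$ into at most $N^4$ intervals of length at most $N^{-2}$. Let $[t,t']$ be one of them, and work conditionally on $\mathscr G_t$ on the event $\{\tau>t\}$. Let $\Omega'$ be the event that

$$\sup_{t\le t''\le t'}\|u_{t''}-e^{(t''-t)\partial_x^2}u_t\|_\infty\le1\qquad\text{and}\qquad\Big|\int_t^{t'}\!\!\int B^{(n)}(u)\,\tilde\xi\Big|\le1\ \text{ for all }n .$$

Under the first condition, $R_{t''}\le5L^2$ and $|B^{(n)}|+|O^{(n)}|\lesssim L^{M+2}$ on $[t,t']$. The stochastic integrals then have quadratic variation $O(N^{-1}L^{2M+4})$. For small $\eta$, the complement of $\Omega'$ thus has probability smaller than any power of $N^{-1}$.

On $\Omega'$ and for $|\sigma|\le\sigma_0$, we have on the box

$$|\lambda_\sigma(\rho*u-h_\circ)|\lesssim\sigma_0^mL^2\ell^{1/2}=N^{2\eta-\kappa/4}\le1 .$$

So on $\Omega'$ the entire function $\sigma\mapsto\mathcal W_{t,t'}(\sigma)U_{t'}(\sigma)$ is bounded by a constant for $|\sigma|\le\sigma_0$. Let $\Pi$ be the value at $\delta$ of its Taylor polynomial of degree $n_0$. By (2.16) and Cauchy's estimates,

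$$0\le\mathcal W_{t,t'}(\delta)U_{t'}(\delta)=\Pi+O(N^{-5})\quad\text{on }\Omega'.$$

Since $\mathcal W_{t,t_1}=\mathcal W_{t,t'}\mathcal W_{t',t_1}$, the tower property gives $\mathbf E[\Pi\mid\mathscr G_t]=U_t(\delta)$ exactly.

By Proposition 2.8 and Gaussian moment bounds, the second moment of $\Pi$ is at most a power of $N$. The second moment of $\mathbf 1_{\tau>t'}\mathcal W_{t,t'}(\delta)U_{t'}(\delta)$ is bounded, because the drift is bounded before $\tau$. So the complement of $\Omega'$ contributes $O(N^{-5})$ to the expectation of either quantity. On $\Omega'$, positivity lets us drop the indicator. We obtain, on $\{\tau>t\}$,

$$\mathbf E\big[\mathbf 1_{\tau>t'}\mathcal W_{t,t'}(\delta)U_{t'}(\delta)\mid\mathscr G_t\big]\le U_t(\delta)+O(N^{-5})\le\big(1+O(N^{-5})\big)U_t(\delta).$$

Iterate over the intervals, using $U_{t_1}=1$ and $U_{t_0}(\delta)\le\frac32$. This proves (2.15).

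*Step 2: moments.* The first bound of the proposition follows from (2.15) with $\mathsf g_1=0$ and $\mathsf g_0$ a multiple of $\pm\mathsf g$. For the second, write

$$e^{\lambda H}=e^{\lambda(\rho*u-h_\circ)}\,e^{\lambda(h_\circ-\tilde ct)}.$$

On $\{\tau>t_1\}$, both $\lambda H$ and $\lambda(\rho*u-h_\circ)$ are bounded on the box. So the last factor is at most a constant $C$ there. Apply (2.15) with $\mathsf g_0=0$ and $\mathsf g_1$ a multiple of $\pm\mathsf g\,(C\wedge e^{\lambda(h_\circ-\tilde ct)})$.

*Step 3: measurable $b$.* Fix $N$. Let $b_j$ be the sequence of Definition 2.7, along which $(\lambda_j,w_j,c_j)\to(\lambda,w,c)$. The bounds hold for $b_j$, uniformly in large $j$. Use Girsanov's theorem to write them under the law of the solution of $\partial_t\tilde h=\partial_x^2\tilde h+f+\tilde\xi$.

For $t>0$, this solution is locally absolutely continuous with respect to Brownian motion in space. More precisely, the law of $\tilde h(t,x+\cdot)$ modulo $2\pi$ is absolutely continuous with respect to $\mathsf P$. So the drifts converge in $L^2$, and the integrals and the Girsanov densities converge in probability. Conditions (a)–(c) are strict, so $\liminf_j\mathbf 1_{\tau_j>t_1}\ge\mathbf 1_{\tau>t_1}$. Fatou's lemma concludes the proof. ∎

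### 2.6 Proof of Theorem 1.2

Let $Y=(e^{\lambda H}-1)/\lambda$, with $Y=H$ if $\lambda=0$. By the definitions of $\mathsf O$ and $\tilde c$,

$$\partial_tH=\partial_x^2H+\lambda(\partial_xH)^2-\tfrac\lambda2\|\rho\|_{L^2}^2+\mathsf O+\rho*\tilde\xi .$$

In this section $P$ is the periodic heat kernel, and convolutions start at time $0$. Itô's formula gives, up to time $\tau$,

$$Y=e^{t\partial_x^2}Y_0+\mathcal M+\mathcal R,\qquad\mathcal M=P*\big(\mathbf 1_{t<\tau}(1+\lambda Y)\,\rho*\tilde\xi\big),\qquad\mathcal R=P*(e^{\lambda H}\mathsf O).\tag{2.17}$$

*Step 1: the error term.* Fix $(t,x)$ with $t\le N^2$. Times $t'\in[t-1,t]$ contribute $O(1)$ to $\mathbf 1_{\tau>t}\mathcal R(t,x)$. Split the remaining times into layers $t-t'\in[4^j,4^{j+1}]$. Split each layer into $r$-boxes $I$ of width at least $r$, where $r=2^j\wedge\ell$, using $O(4^jr^{-2})$ time intervals. Then

$$\sum_I\sup_IP(t-\cdot,x-\cdot)\lesssim4^jr^{-3}.$$

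The difference of the kernels at $x$ and $x'$ gains a further factor $1\wedge2^{-j}|x-x'|$. By Proposition 2.9, the contribution of the layer in $L^k$ is at most a constant times

$$4^jr^{\alpha_1-3}=2^{j(\frac12-\frac\gamma2)}(2^j/r)^{3-\alpha_1}\le2^{j(\frac12-\frac\gamma4)} .$$

For $2^j>\ell$ we used $(N/\ell)^2=N^{\gamma/5}\le\ell^{\gamma/4}$. Summing over $j$,

$$\|\mathbf 1_{\tau>t}\mathcal R(t,x)\|_k\lesssim N^{\frac12-\frac\gamma4},\qquad\|\mathbf 1_{\tau>t}(\mathcal R(t,x)-\mathcal R(t,x'))\|_k\lesssim(1+|x-x'|)^{1/2}.\tag{2.18}$$

In the same way, for $0\le t-t'\le\ell^2$,

$$\Big\|\mathbf 1_{\tau>t}\int_{t'}^t\big(e^{(t-t'')\partial_x^2}\mathsf B_{t''}\big)(x)\,dt''\Big\|_k\lesssim\ell^{1/2}.\tag{2.19}$$

Before $\tau$, these quantities are heat convolutions of bounded functions. They are therefore Hölder continuous, with constants polynomial in $N$. Take $k$ large and use a union bound over a grid of polynomial size. With probability tending to one, (2.18) and (2.19) then hold pathwise for all $t\le\tau\wedge N^2$, with an extra factor $N^{\eta/2}$. We take $\eta<\gamma/4$.

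*Step 2: conditions (a) and (b) do not fail.* By the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion, with probability tending to one, the increments of $\mathcal M$ and of $P*\tilde\xi$ on $[0,N^2]$ are at most $N^{\eta/2}(1+|z-z'|)^{1/2}$. We work on this event and on that of Step 1, with $t\le\tau\wedge N^2$.

By (2.17), $[Y_t]\lesssim N^{\eta/2}$. By (c), also $[H_t]\lesssim N^{\eta/2}$. Apply $1-\rho*$ to the mild equation for $u$, and use $|\mathsf B|\lesssim1$ and $\|(1-\rho*)P(t,\cdot)\|_{L^1}\lesssim1\wedge t^{-1}$. This gives

$$\|u_t-\rho*u_t\|_\infty\lesssim N^{\eta/2}.\tag{2.20}$$

Hence $[u_t]\lesssim N^{\eta/2}$. The mild equation on $[t',t]$ and (2.19) now give $\|u_t-u_{t'}\|_\infty\lesssim N^{\eta/2}\ell^{1/2}$ for $t-t'\le\ell^2$. So for large $N$, only (c) can fail up to time $N^2$.

*Step 3: convergence.* Let $Y_\varepsilon(t,x)=\sqrt\varepsilon\,Y(t/\varepsilon^2,x/\varepsilon)$, and rescale $H$ and $\mathcal R$ in the same way. Put $a_\varepsilon=\varepsilon^{-1/2}\lambda$, $\tau_\varepsilon=\varepsilon^2\tau$ and $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$. Let $\bar Y_\varepsilon$ solve

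$$\partial_t\bar Y_\varepsilon=\partial_x^2\bar Y_\varepsilon+(1+a_\varepsilon\bar Y_\varepsilon)\,\rho_\varepsilon*\xi,\qquad\bar Y_\varepsilon(0)=Y_\varepsilon(0).$$

It is classical that solutions of this Itô equation converge, uniformly on $[0,1]\times\mathbf T$ and in probability, to the solution with unmollified noise [Wal86, BC95]. That solution is $(e^{ah}-1)/a$, where $h$ is KPZ$(a)$, and it is $h$ itself if $a=0$. The function $h$ is continuous, by the strict positivity theorem of [Mue91].

Before $\tau_\varepsilon$, the difference $D_\varepsilon=Y_\varepsilon-\bar Y_\varepsilon$ solves

$$D_\varepsilon=a_\varepsilon P*(\mathbf 1_{t<\tau_\varepsilon}D_\varepsilon\,\rho_\varepsilon*\xi)+\mathcal R_\varepsilon .$$

By (2.18), the Burkholder–Davis–Gundy inequality and Gronwall's lemma, $\|\mathbf 1_{t<\tau_\varepsilon}D_\varepsilon(t,x)\|_k\lesssim\varepsilon^{\gamma/4}$ for $t\le1$. By Kolmogorov's criterion, the stochastic integral tends to zero uniformly. By Step 1, so does $\mathcal R_\varepsilon$. Therefore $H_\varepsilon-h\to0$ in probability, uniformly for $t\le\tau_\varepsilon\wedge1$.

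Together with Step 2, this shows that

$$\limsup_{\varepsilon\to0}\mathbf P(\tau_\varepsilon\le1)\le\mathbf P\Big(\sup_{[0,1]\times\mathbf T}|h|\ge A_1-1\Big).$$

The right hand side tends to zero as $A_1\to\infty$. Finally take $C_\varepsilon=\varepsilon^{-3/2}(w+\tilde c)$. Then $h_\varepsilon-H_\varepsilon\to0$ by (2.20), and the theorem follows. ∎

## 3 Application to weak universality problems

### 3.1 Periodic forces – proof of Theorem 1.4

Suppose first that $G$ is smooth with mean zero, and let $b(g)=G(g(0))$ and $m\ge2$. The average of $G(c+\cdot)$ over $c$ vanishes, so $\mu_1=v_1=0$.

**A covariance bound.** Let $S_s(z)=2(C_s(0)-C_s(z))$. By Lemma 2.1,

$$S_s(t,x)\ \uparrow\ \int\frac{1-e^{-k^2|t|}\cos kx}{k^2}\,\frac{dk}{2\pi}=S(t,x).$$

Take two or three points $z_i$, and nonzero integers $k_i$ with sum zero. Then

$$\mathbf Ee^{i\sum k_iZ_s(z_i)}=\exp\Big(\tfrac12\sum_{i<j}k_ik_jS_s(z_i-z_j)\Big)\le e^{-c'd}\qquad\text{if }d:=\operatorname{diam}\{z_i\}\le2s,\tag{3.1}$$

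for a constant $c'>0$. Indeed, one of the points is at distance at least $d/2$ from the others. For a small constant $c''$, the value of $Z_{c''d}$ at that point is independent of its values at the others, and has variance of order $d$. Since $\hat C_s\ge\hat C_{c''d}$, the bound follows. It justifies the limits $s\to\infty$ and the differentiations in $\theta$ below, by dominated convergence.

**The second order.** The coefficient in (2.12) with $n=2$ is

$$\mathbf E\Big[G'(\psi(0))\int K_s(z)\,G\big(\psi(-z)-wt\big)\,dz\Big].$$

Take $\varphi=c+\theta x$ and average over $c$. The result is

$$\sum_{k\ne0}ik|\hat G_k|^2\int K_s(z)\,e^{ik(wt+\theta x)}e^{-k^2S_s(z)/2}\,dz .$$

Apply $\frac12\partial_\theta^2$ at $\theta=0$, pair $k$ with $-k$, and let $s\to\infty$. This gives

$$\mu_2(b,w)=a_G(w).\tag{3.2}$$

By parabolic scaling, the $k$-th term of (1.4) is $O(k^{-5}|\hat G_k|^2)$, and its derivative in $f$ is $O(k^{-8}|\hat G_k|^2)$. So $a_G$ is $\mathcal C^1$ for every bounded measurable $G$, with

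$$a_G(0)=0,\qquad a_G'(0)=c_*\sum_{k\ge1}k^{-8}|\hat G_k|^2.\tag{3.3}$$

To determine the sign, substitute $x=y\sqrt t$. The integral in (1.4) becomes

$$\int y^2P(1,y)\int_0^\infty t\sin(kft)\,e^{-k^2S(1,y)\sqrt t/2}\,dt\,dy .$$

For $c>0$, the function $e^{-c\sqrt t}$ is the Laplace transform of a probability measure on $(0,\infty)$. Moreover,

$$\int_0^\infty t\sin(kft)\,e^{-\varrho t}\,dt=\frac{2\varrho kf}{(\varrho^2+k^2f^2)^2}.$$

So for $f\ne0$, every integral in (1.4) is nonzero and has the sign of $f$.

**The third order at $w=0$.** Let $m=3$. We claim that $\mu_3(b,0)=0$.

Since $\mu_2(b,0)=0$, the coefficient $B^{(2)}$ is the constant $v_2$. It contributes to (2.12) a multiple of $G'(\psi(0))$, whose average over $c$ vanishes. The remaining terms are

$$G'(\psi)\,K_s*\big(G'(\psi)\,K_s*G(\psi)\big)+\tfrac12G''(\psi)\big(K_s*G(\psi)\big)^2,$$

evaluated at $z_0=0$. Take expectations with $\varphi=c+\theta x$, average over $c$, and let $s\to\infty$. Write $P_{ij}=P(z_i-z_j)$, and order the two times in the second term. We obtain

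$$-\sum_{k_0+k_1+k_2=0}\hat G_{k_0}\hat G_{k_1}\hat G_{k_2}\int_{t_2<t_1<0}k_0P_{01}\,(k_0P_{02}+k_1P_{12})\,\mathcal E\,dz_1dz_2,\tag{3.4}$$

$$\mathcal E=\exp\Big(i\theta\sum_jk_jx_j+\tfrac12\sum_{i<j}k_ik_jS(z_i-z_j)\Big).$$

All $k_j$ are nonzero. We use the fluctuation–dissipation identity $\partial_tS=P$ for $t>0$. It gives

$$\partial_{t_2}\mathcal E=-\tfrac12k_2(k_0P_{02}+k_1P_{12})\,\mathcal E .$$

Integrating in $t_2$, and including the sign in (3.4), leaves $2k_0k_2^{-1}P_{01}\mathcal E$ at $t_2=t_1$. Symmetrising in the indices $1$ and $2$ turns this into

$$\frac{k_0}{k_1k_2}(k_1P_{01}+k_2P_{02})\,\mathcal E=-\frac2{k_1k_2}\,\frac d{dt_1}\big(\mathcal E|_{t_2=t_1}\big).$$

Integrating in $t_1$ leaves $-2k_0\,\mathcal E/(k_0k_1k_2)$, with all three times equal. By translation invariance, the spatial integral of this $\mathcal E$ is symmetric in $(k_0,k_1,k_2)$. Since $k_0+k_1+k_2=0$, the sum (3.4) vanishes for every $\theta$. This proves the claim.

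By the continuity statement of Proposition 2.6,

$$\mu_3(b,w)\to0\quad\text{as }w\to0,\ \text{ uniformly for bounded }\|G\|_\infty.\tag{3.5}$$

**Conclusion.** Now let $G$ be bounded and measurable. Both models of Theorem 1.4 are of the form (1.1), with

$$b_\varepsilon(g)=\delta\big(G(g(0))-\hat G_0\big),\qquad f_\varepsilon=f+\delta\hat G_0 .$$

In Definition 2.7 we use mollifications of $G$. For $m=2$ and $m=3$, we have $|\lambda|\lesssim\delta^2$ because $\mu_1=0$. Since $v_1=0$, the bounds (2.13) give $w=f_\varepsilon+O(\delta^2)$. These bounds are uniform in the mollification, and (3.2) passes to the limit.

In case (i), take $m=2$ and $\delta=\varepsilon^{1/4}$. Then $\varepsilon^{-1/2}\Lambda_2=a_G(w)\to a_G(f)$.

In case (ii), take $m=3$, $\delta=\varepsilon^{1/6}$ and $f=0$. By (3.3) and (3.5),

$$\varepsilon^{-1/2}\Lambda_3=\delta^{-1}a_G\big(\delta\hat G_0+O(\delta^2)\big)+o(1)\to\hat G_0\,a_G'(0).$$

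Theorem 1.2 applies in both cases. ∎

### 3.2 Gradient nonlinearities – proof of Theorem 1.5

Choose regular approximations $b_j$ with the same symmetries as $b$. Then $\mu_n(b_j,w)$ does not depend on $w$. Pass to a subsequence along which it converges for every $n$, and call the limit $\mu_n$. Using $\delta b_j$ in Definition 2.7 gives

$$\Lambda_m(\delta b,f)=\sum_{n=1}^m\delta^n\mu_n .$$

The convergence statement follows from Theorem 1.2 with $\delta=\varepsilon^{1/(2m)}$.

The increments of $Z_1+Z_{1,\infty}$ at a fixed time have variance $S(0,x)=|x|/2$. So (2.12) gives the stated formula for $\mu_1(b_j)$. By the Cameron–Martin theorem, it equals

$$2\,\mathbf E\big[b_j(W)\big((W(1)-W(-1))^2-1\big)\big],$$

which passes to the limit in $j$.

Finally, suppose that $b_j(-g)=b_j(g)$, and take $a=0$ and $m>n$. The map $B(\sigma,h)\mapsto-B(-\sigma,-h)$ fixes the term $\sigma b_j$. Since $-Z_s$ has the law of $Z_s$, it also preserves the conditions that determine the counterterms. It sends $\mu_n$ to $(-1)^{n+1}\mu_n$. By uniqueness, $\mu_n=0$ for even $n$. ∎

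## Appendix A Proof of the Gaussian lemmas in Section 2

*Proof of Lemma 2.1.* Let $C^0$ have Fourier transform

$$\sum_{i=1}^{20}(1+\mathfrak p)^{-i}=\frac{1-(1+\mathfrak p)^{-20}}{\mathfrak p}.$$

Its rescalings satisfy $\hat C^0_s=(1-(1+s^4\mathfrak p)^{-20})/\mathfrak p$, so $\partial_s\hat C_s^0|_{s=1}=80(1+\mathfrak p)^{-21}$. Thus $C^0$ has all the required properties except compact support.

Each derivative in $(\omega,k)$ improves the decay of $\hat C^0$ by at least a factor $(1+\mathfrak p)^{-1/4}$. So $C^0$ agrees with a Schwartz function away from the origin. Let $C_1=\chi(\cdot/\varrho)\,C^0$. As $\varrho\to\infty$, the difference $E=C^0-C_1$ tends to zero in Schwartz space, and so does $\partial_sE_s|_{s=1}$. The two-sided bounds therefore hold for large $\varrho$.

Monotonicity in $s$ follows by scaling. The limit is unchanged, because $\hat E_s=s^4\hat E(s^2\omega,sk)\to0$ away from the origin. ∎

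We next record Girsanov's formula for formal series. Let $K$ be one of the kernels $K_s$, let $D$ be a bounded space-time box, and let $\vartheta>0$. Let $\psi=\psi'+\vartheta K*\tilde\xi$, where $\psi'$ is a continuous Gaussian or deterministic field independent of $\tilde\xi$. Let $\mathcal H$ be the formal solution of $\mathcal H=\psi+K*(\mathbf 1_DB(\mathcal H))$. Let $\Xi$ be a smooth functional of the field on a bounded set, with polynomially bounded derivatives. Then

$$\mathbf E\,\Xi(\mathcal H)=\mathbf E\Big[\Xi(\psi)\exp\Big(\frac1\vartheta\int_DB(\psi)\,\tilde\xi-\frac1{2\vartheta^2}\int_DB(\psi)^2\Big)\Big].\tag{A.1}$$

To see this, first replace the square in $q$ by a smooth bounded truncation. The equation then has a true solution which is smooth in $\sigma$. Girsanov's theorem gives (A.1) for real $\sigma$, and we compare Taylor coefficients. Each coefficient is the expectation of a polynomially bounded expression in Gaussian fields and Itô integrals. So the truncation can be removed by dominated convergence.

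*Proof of Lemma 2.3.* The functional $\mathcal F_s^{\iota,(n)}(z)$ is a finite sum of integrals over a bounded region. Each integrand is a product of factors $p_{\iota_j}(z_j)$ and of coefficients of moments $\mathbf E\prod_jX_{\iota_j}(z_j)$. It suffices to bound these coefficients and their derivatives in $\varphi$. They do not change if $B$ is replaced by $\mathbf 1_DB$ in the equation for $\mathcal H$, where $D$ is a sufficiently large box of bounded size around $z$.

Let $\mathcal K$ be the Hilbert space with squared norm $\int k^2+(\partial_tk)^2+(\partial_x^2k)^2$. In the strip we add the condition $k(0,\cdot)=0$. Since $\hat C_s\gtrsim(1+\mathfrak p)^{-1}$, the space $\mathcal K$ embeds continuously in the Cameron–Martin space of $Z_s$. In the strip this follows by odd reflection in time, uniformly in $N$.

The kernel $K_s$ is integrable, and $(\partial_t-\partial_x^2)K_s$ is a Dirac mass plus a smooth compactly supported function. So convolution with $K_s$ is bounded from $L^2$ to $\mathcal K$. By duality, there is $\vartheta>0$ such that the covariance of $Z_s$ dominates $2\vartheta^2$ times that of $K_s*\tilde\xi$. We may therefore write

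$$Z_s=\vartheta K_s*\tilde\xi+Z',$$

where $Z'$ is independent of $\tilde\xi$ and has covariance at least $\frac12C_s$. In particular, $\mathcal K$ embeds continuously in the Cameron–Martin space of $Z'$.

Apply (A.1). Each coefficient becomes the expectation of an expression in which $b$ is not differentiated. All moments of this expression are bounded by a polynomial in the oscillation of $\varphi_*+\varphi$ near $D$. They are thus bounded by a power of $R+[\Phi]_s$, with constants depending on $b$ only through $\|b\|$.

It remains to treat derivatives in $\varphi$. Freeze $c=(\varphi_*+\varphi)(z)$, and write the exponential in $X_1(z_j)$ as

$$e^{-\lambda_\sigma((\varphi_*+\varphi)(z_j)-c)}\;e^{\lambda_\sigma((\rho*\psi)(z_j)-c)} .$$

The coefficients of the first factor are deterministic polynomials, which we differentiate directly. Everything else depends on $\varphi$ only through $\varphi+Z'$. A direction $k$, cut off outside a neighbourhood of $D$, has $\mathcal K$-norm $O(\|k\|_s)$. By the Cameron–Martin formula for $Z'$, a derivative of order $j$ of the expectation is at most $\sqrt{j!}$ times the $L^2$ norm of the integrand, times the product of the Cameron–Martin norms of the directions. This is the bound required in Definition 2.2. ∎
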